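\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\Yr}{Y_{\mathrm{reg}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\title{Compactness of stable minimal surfaces in four-space}
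\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An oriented stable minimal surface of bounded area in a ball of $\R^4$ can have arbitrarily large curvature and genus. We show that nevertheless, on each connected piece of a definite size, one of its two Gauss maps is nearly constant. It follows that any varifold limit of such surfaces is locally a finite sum of branched minimal disks, whatever the multiplicity.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Stable two-sided minimal surfaces in $\R^3$ satisfy an interior curvature estimate \cite{Schoen}, and stable minimal hypersurfaces of bounded area have a good compactness theory \cite{SSY,SS}. In codimension two there is no such estimate. The complex curves $w^2=t\,p(z)$ minimize area, and for small $t$ their area in the unit ball is close to $2\pi$, but they can have any number of handles there. We ask how a sequence of stable surfaces of bounded area in $\R^4$ can degenerate, and whether its limit is still a minimal surface in the classical sense.

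All surfaces below are oriented and without boundary, but need not be connected. A minimal immersion $X\colon\Sigma\to\R^4$ is \emph{stable} if the second variation of area is nonnegative on compactly supported normal fields. Its Gauss map has two holomorphic components $g_\pm\colon\Sigma\to\CP^1$. On a connected surface, one of them is constant exactly when $X$ is holomorphic for an orthogonal complex structure on $\R^4$.

Complete stable surfaces are understood.

\begin{theorem}[\cite{LWZ}; the parabolic case is due to Micallef \cite{M}]\label{bernstein}
On a complete connected stable minimal surface in $\R^4$, one of $g_+$ and $g_-$ is constant.
\end{theorem}

With quadratic area growth the surface is moreover algebraic \cite{EFM}. In codimension one, a Bernstein theorem gives a local estimate by rescaling at a point of maximal curvature. Here that procedure yields a complex curve and no contradiction. In particular it does not prevent one surface from containing many small necks or near-branch points, at unrelated scales, with $g_+$ nearly constant on some and $g_-$ on others. Our main result says that these two kinds of degeneration stay a definite distance apart.

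\begin{definition}
For $x\in\Sigma$, let $P(x,r)$ be the component of $X^{-1}(B_r(X(x)))$ which contains $x$. A subset of $\Sigma$ is \emph{$\delta$-pure of sign $\pm$} if its image under $g_\pm$ has diameter at most $\delta$.
\end{definition}

\begin{theorem}\label{purity intro}{\rm (\ref{purity})}
For all $\Lambda,\delta>0$ there is $\epsilon>0$ with the following property. Let $X\colon\Sigma\to B_1\subset\R^4$ be a proper stable minimal immersion of area at most $\Lambda$. Then $P(x,\epsilon)$ is $\delta$-pure whenever $|X(x)|\le\frac12$.
\end{theorem}

The sign may depend on $x$, as a union of curves holomorphic for different complex structures shows. By the Caccioppoli inequality, the Gauss map in question has energy $\cO(\Lambda\delta^2)$ on $P(x,\epsilon/2)$. The other one admits no bound.

We deduce a compactness theorem.

\begin{theorem}\label{compactness intro}{\rm (\ref{compactness})}
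Let $X_k\colon\Sigma_k\to U$ be proper stable minimal immersions into an open subset of $\R^4$, with locally uniformly bounded area. Then a subsequence converges to a varifold which, near every point of $U$, is a finite sum of branched minimal disks with positive integer multiplicities.
\end{theorem}

Thus the limit has isolated branch points, and at every point a unique tangent cone, which is a union of planes. No triple junctions form. If the $X_k$ only have Morse index at most $I$, the same holds away from at most $I$ points. Theorem \ref{purity intro} also gives a sheeting theorem near generic unions of planes, see Corollary \ref{sheeting}.

Under a genus bound, the conclusion of Theorem \ref{compactness intro} is classical and does not need stability. For area minimizers it follows from the regularity theory of \cite{Chang,DSS}. For a general stationary integral $2$-varifold in Euclidean space, the singular set has dimension at most one \cite{OAI}; this allows triple junctions and does not describe the varifold near its singular points. Finer results near planes of multiplicity two, under additional hypotheses, are in \cite{HS,BMW}. We assume nothing about genus, embeddedness or multiplicity. We do use that the ambient metric is flat, and our $\epsilon$ is not effective.

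The proof is by rescaling at the smallest scale where purity fails. Below that scale one Gauss map is a bounded holomorphic function, so the surface lifts to a pseudoholomorphic curve of bounded area in twistor space \cite{ES}. Hence the limit is locally a curve with multiplicities, whose singular points carry signs. We never analyze the topology which disappears at a singular point. We use only that limits of holomorphic functions are continuous there. By duality, this allows test sections with poles in the stability inequality, and the poles allowed by the two signs interact. The main points are that a multiple branch of one sign cannot be continued to a singular point of the other (Section \ref{sec:wild}), and that a branched cover of a plane cannot have singular points of both signs (Lemma \ref{flat}). The latter is a monodromy argument.

From \cite{LWZ} we take the identity \eqref{sum}, the use of duality to extract square integrable meromorphic sections from stability, and the idea of reducing their poles by multiplying with a coordinate.

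\section{Gauss maps, second variation, and twistor lifts}

In this section we set up the stability inequality and recall the compactness results that we need. We write $\|\cdot\|$ for the $L^2$ norm. Reversing the orientation of $\R^4$ exchanges $+$ and $-$, so each statement has a mirror image, which we use freely.

\subsection{Second variation}
Write $\R^4\otimes\C=\C^2\otimes\C^2$ so that the isotropic vectors are the decomposable tensors. The two factors of $\partial X$ define $g_+$ and $g_-$. Let $H_\pm=g_\pm^*\cO(1)$, with the Fubini--Study metric and Chern connection $\partial+\db$. Let $\tau_1,\tau_2$ and $\sigma_1,\sigma_2$ be the coordinate sections of $H_+$ and $H_-$, and put
\[
a_+^2=\textstyle\sum_i|\partial\tau_i|^2,\qquad a_-^2=\sum_j|\partial\sigma_j|^2 .
\]
Then $a_\pm$ is a constant multiple of $|dg_\pm|$. The map $\partial X$ identifies $H_+\otimes H_-$ with the canonical bundle, isometrically up to a constant factor. The complexified normal bundle is $L\oplus\bar L$, where $L=H_+\otimes H_-^{-1}$.

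By \cite{M}, see also \cite[Section 2]{LWZ}, the index form on compactly supported sections of $L$ is a positive multiple of
\begin{equation}\label{Q}
Q(s)=\int|\db s|^2-a_-^2|s|^2=\int|\partial s|^2-a_+^2|s|^2 .
\end{equation}
By \cite[Lemma 3.1]{LWZ}, compactly supported sections $\psi$ of $H_+$ and $\chi$ of $H_-$ satisfy
\begin{equation}\label{sum}
\textstyle\sum_jQ(\psi\bar\sigma_j)=\|\db\psi\|^2,\qquad \sum_iQ(\bar\chi\tau_i)=\|\db\chi\|^2 .
\end{equation}
Let $T(\psi,\chi)$ be the $2\times2$ matrix with entries $Q(\psi\bar\sigma_j,\bar\chi\tau_i)$. It is complex bilinear, and is an integral over $\supp\psi\cap\supp\chi$.

\begin{lemma}\label{T}
On a stable surface, for $\psi$ and $\chi$ as above,
\begin{align}
|T(\psi,\chi)|&\le\|\db\psi\|\,\|\db\chi\|,\label{CS}\\
|T(\psi,\chi)|&\le C\int(|\partial\psi|+a_+|\psi|)(|\db\chi|+a_+|\chi|).\label{Tbound}
\end{align}
If a linear combination $\tau$ of $\tau_1,\tau_2$ satisfies $c\le|\tau|\le1$ on $\supp\chi$, then
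\begin{equation}\label{hardy}
\|a_+\chi\|\le c^{-1}\|\db\chi\| .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is Cauchy--Schwarz for $Q$, combined with \eqref{sum}. For the second, insert
\begin{equation}\label{derivs}
\partial(\psi\bar\sigma_j)=(\partial\psi)\bar\sigma_j,\qquad
\partial(\bar\chi\tau_i)=\overline{\db\chi}\,\tau_i+\bar\chi\,\partial\tau_i
\end{equation}
in the last expression in \eqref{Q}. For the third, apply that expression to $s=\overline{\chi/\tau}$.
\end{proof}

Suppose $g_+$ is constant. We choose the basis so that $\tau_2=0$, and trivialize $H_+$ by $\tau_1$. Then $\psi$ is a function, $\chi$ is a $(1,0)$-form, and $\sigma_j=dz_j$ for complex linear coordinates $z_1,z_2$ in which $X$ is holomorphic. Write $g=dz_2/dz_1$, which represents $g_-$, and $\psi'=\partial\psi/dz_1$. By \eqref{derivs}, the nonzero entries of $T$ are, up to a constant factor,
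\begin{equation}\label{Thol}
\int D_j\psi\;\db\chi,\qquad\text{where}\quad D_1\psi=\frac{\psi'}{1+|g|^2},\quad D_2\psi=\bar g\,D_1\psi .
\end{equation}

\subsection{Limits of pure surfaces}
We use the following standard facts \cite{Allard,Simon} about a minimal immersion which is proper over $B_r(X(x))$.
\begin{itemize}
\item A nonnegative subharmonic function $v$ satisfies the mean value inequality $\pi r^2v(x)\le\int_{P(x,r)}v$. In particular $P(x,r)$ has area at least $\pi r^2$.
\item There are small constants $\delta_0,c_0>0$ such that $P(x,c_0r)$ is a single graph, with uniform scale invariant estimates, provided that $P(x,r)$ either has area at most $(1+\delta_0)\pi r^2$ or is $\delta_0$-pure of both signs.
\end{itemize}

We also use the regularity theorem for pseudoholomorphic cycles, in the generality of \cite{DSS}; see also \cite{RT,DW}. It says that in a smooth almost complex manifold, an integral $2$-cycle whose oriented tangent planes are complex lines is, near each point, a finite sum of \emph{branches} with positive integer multiplicities. The branches are images of injective pseudoholomorphic disks, embedded away from their common center and meeting only there.

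A point $g_+\in\CP^1$ determines an orthogonal complex structure $J_{g_+}$ on $\R^4$. On a $\delta_0$-pure surface of sign $+$ we regard $g_+$ as a bounded holomorphic function.

\begin{lemma}\label{lifts}
Let $X_k\colon P_k\to B$ be proper minimal immersions into a ball, of bounded area and $\delta_0$-pure of sign $+$. Let $f_k\colon P_k\to\C^N$ be holomorphic and uniformly bounded, and put $\Phi_k=(X_k,g_+,f_k)$. Along a subsequence, the currents $\Phi_{k*}[P_k]$ converge to a pseudoholomorphic cycle $\cC$ in $B\times\C^{N+1}$, and the images of $\Phi_k$ converge locally to $\supp\cC$.

The projection $X\colon\supp\cC\to B$ has finite fibers. On each branch, $X$ is a branched minimal immersion and $g_+,f$ are holomorphic. The area measures of the $X_k$ converge to that of $X|_\cC$.
\end{lemma}

\begin{proof}
The maps $\Phi_k$ are pseudoholomorphic for $J_{g_+}\oplus i$. By the Caccioppoli inequality for $(g_+,f_k)$, with cut-off functions pulled back from $B$, their areas are locally bounded. Hence the currents subconverge to an integral cycle. The limit has complex tangent planes by Wirtinger's inequality, and the supports converge by monotonicity. The area of $X_k$ is the integral of the fundamental form of $J_{g_+}$, so it passes to the limit.

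On a pseudoholomorphic curve, $X$ is conformal and harmonic \cite{ES}. It is not constant on any irreducible component of $\cC$, since that component would be a compact curve in $\C^{N+1}$. So the fibers of $X$ are discrete, and they are compact.
\end{proof}

The \emph{order} of a branch is the integer $m\ge1$ such that $|X(w)-X(0)|$ is comparable to $|w|^m$ in a holomorphic coordinate $w$.

\section{The limit of a locally pure sequence}\label{sec:limit}

Here we construct a limit space for the rescaled surfaces and describe its local structure.

\begin{definition}
A \emph{locally pure sequence} consists of proper stable minimal immersions $X_k\colon\Sigma_k\to B_{R_k}$, with $R_k\to\infty$, and points $x_k\in X_k^{-1}(0)$, such that:
\begin{enumerate}
\item the area over any ball of radius $r$ in $B_{R_k}$ is at most $Cr^2$, with $C$ independent of $k$;
\item $P(x,1)$ is $\delta_0$-pure whenever $|X_k(x)|\le R_k-1$.
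\end{enumerate}
\end{definition}

We fix such a sequence until the end of Section \ref{sec:tame}. To avoid passing repeatedly to subsequences, we fix a nonprincipal ultrafilter. Limits in $k$, and statements for large $k$, refer to it.

\subsection{The limit space}
Let $d_k(x,x')$ be the infimum of the diameter of $X_k(\gamma)$ over all paths $\gamma$ from $x$ to $x'$. Let $Y$ be the pointed limit of $(\Sigma_k,d_k,x_k)$, with limit map $X\colon Y\to\R^4$ and limit area measure $\mu$. We represent $y\in Y$ by a sequence $y_k$, and let $P(y,r)$ be the part of $\lim P(y_k,r)$ over $B_r(X(y))$. It is open and closed in $X^{-1}(B_r(X(y)))$.

The set $P(x,r)$ contains the $d_k$-ball of radius $r$ and has $d_k$-diameter at most $2r$. By the area bounds, at most $C(R/r)^2$ such sets can be disjoint over a ball of radius $R$. Therefore closed bounded subsets of $Y$ are compact, and $X$ is proper with finite fibers. Two points at distance $d$ lie in a continuum of diameter $d$, so $Y$ is connected and locally connected.

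We call $y$ \emph{regular} if for some $r$ the $P(y_k,r)$ are single graphs which converge smoothly. The regular points form an open set $\Yr$, which is a stable minimal surface. Compactly supported sections on $\Yr$ can be transplanted to $\Sigma_k$ for large $k$.

A point $y\notin\Yr$ is assigned to $E_+$ or $E_-$ according to the sign of $P(y_k,1)$. Since purity of both signs implies regularity, $E_+$ and $E_-$ are well defined closed sets at distance at least $\frac12$. We put $U_\pm=\Yr\cup E_\pm$.

\begin{lemma}\label{local}
Let $y\in U_+$, let $r$ be small, and apply Lemma \ref{lifts} to $P(y_k,r)$ and some $f_k$.
\begin{enumerate}
\item The $\Phi_k$ converge locally uniformly to a continuous proper surjection $\Phi\colon P(y,r)\to\supp\cC$.
\item To each $y'\in P(y,r)$ belongs a nonzero sum $\cC_{y'}$ of branches at $\Phi(y')$. The germ of $\cC$ at $\xi$ is $\sum_{\Phi(y')=\xi}\cC_{y'}$, and $\Phi$ maps small neighborhoods of $y'$ onto neighborhoods of $\Phi(y')$ in $\supp\cC_{y'}$.
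\item The point $y'$ is regular if and only if $\cC_{y'}$ is a single branch of multiplicity one and order one.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\Phi_k(P(y'_k,\rho))$ are connected, and converge into the part of $\supp\cC$ over $\bar B_\rho(X(y'))$. Since $X$ has finite fibers, the components of this part have diameter tending to zero with $\rho$. This gives (1).

The limit cycles of the $P(y'_k,\rho)$ are subcycles of $\cC$ through $\Phi(y')$, and decrease as $\rho$ decreases. Their germs therefore stabilize, and we let $\cC_{y'}$ be the eventual germ. For small $\rho$, the sets $P(y',\rho)$ with $\Phi(y')=\xi$ are disjoint and cover the preimage of a neighborhood of $\xi$. This gives (2). Finally, (3) follows from the convergence of areas and Allard's theorem.
\end{proof}

In particular $g_+$ is continuous on $U_+$. Let $A\subset U_+$ be compact. Consider holomorphic sections $f_k$ of $H_+$, bounded in $L^2$ on the $\eta$-neighborhoods of sets converging to $A$, for some $\eta>0$. Locally we trivialize $H_+$ by a combination of the $\tau_i$. The $f_k$ are then locally bounded by the mean value inequality, and by Lemma \ref{local} they converge uniformly near $A$. We call the limit a \emph{limit section} of $H_+$ near $A$. Limit functions are defined in the same way.

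\subsection{Charts}
Let $y\in E_+$. The sum of the orders of the distinct branches of $\cC_y$ is bounded by the area ratio. Choose $f$ so that this sum is maximal among all finite families of limit functions near $y$. Then take $r<\frac1{40}$ so small that the cycle of $P(y,2r)$ consists of these branches, that they are disks over $B_r(X(y))$, that $X$ immerses them away from the center, and that $y$ is the only point of $P(y,2r)$ over $X(y)$.

We call the part of $P(y,2r)$ over $B_r(X(y))$, together with $\Phi$, a \emph{positive chart} with center $y$. A point \emph{lies over} a branch if $\Phi$ maps it to the punctured branch. A branch is \emph{simple} if its multiplicity is one, and otherwise \emph{multiple}. By Lemma \ref{local}, a punctured simple branch is identified with a punctured disk in $\Yr$. The fiber of $\Phi$ through a regular point over a multiple branch contains a second point.

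\begin{lemma}\label{factor}
Let $\Gamma$ be a branch of a positive chart, and let $C\subset\bar\Gamma$ be a continuum containing the center. Every limit function near $\Phi^{-1}(C)$ has the form $F\circ\Phi$ over a neighborhood of $C$, with $F$ holomorphic.
\end{lemma}

\begin{proof}
Adjoin the function to $\Phi$ near $y$. By maximality, each old branch is covered by exactly one new branch, with degree one. This proves the claim near the center. Along $C$, consider the polynomial whose roots are the values of the function on a fiber of $\Phi$, counted with the multiplicities of the $\cC_{y'}$. Its coefficients are holomorphic, by Lemmas \ref{lifts} and \ref{local}. Its roots all coincide near the center, hence everywhere.
\end{proof}

By the mean value inequality, limit sections near $N$ satisfy
\begin{equation}\label{mean}
|f(y)|\le C_N\|f\|_{L^2(N)}
\end{equation}
in two cases: when $N$ is a compact neighborhood of $y$, and when $y$ is a center and $N$ is the preimage of a small closed disk about the center in any one branch.

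\begin{lemma}\label{jensen}
On a multiple branch of a positive chart, $g_+$ is constant.
\end{lemma}

\begin{proof}
Suppose $g_+$ is not constant on a branch of multiplicity $\nu\ge2$. After an affine change of the function $g_+$, it maps a small disk in the punctured branch isomorphically onto the unit disk $D$. The corresponding part $\Delta_k$ of $P_k=P(y_k,2r)$ is a proper branched cover of $D$ of degree $\nu$. Let $n_k$ be the number of its critical values in $\frac12D$.

There is a disk in $\frac12D$, with center $c_k$ and radius at least $c(n_k+1)^{-1/2}$, which contains no critical value. Let $\beta$ be a standard cut-off function on this disk, equal to $1$ on the concentric disk of half the radius. Define $\lambda$ on $P_k$ to be $j\beta(g_+)$ on the $j$-th sheet of $\Delta_k$ over the disk, and zero elsewhere. Then
\[
\frac{\db\lambda}{g_+-c_k}=\phi\,d\bar g_+,\qquad|\phi|\le C(n_k+1).
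\]
By \eqref{hardy}, compactly supported $(1,0)$-forms $\omega$ on $P_k$ satisfy $|\int\phi\,d\bar g_+\wedge\omega|\le C\|\phi\|\,\|\db\omega\|$. So we can solve $\db u=\phi\,d\bar g_+$ with $\|u\|\le C\|\phi\|$.

The function $f_k=\lambda-(g_+-c_k)u$ is holomorphic on $P_k$. It takes the values $1,\dots,\nu$ on the fiber of $\Delta_k$ over $c_k$. Its $L^2$ norm, and hence its supremum on $\Delta_k$, is $\cO(n_k+1)$. Its discriminant is thus a holomorphic function on $D$, of modulus at least $1$ at $c_k$, bounded by a fixed power of $C(n_k+1)$, and zero at every critical value. Jensen's formula gives $n_k\le C\log(n_k+2)$, so $n_k$ is bounded. But then $f_k$ defines a limit function which is not constant on a fiber of $\Phi$, contrary to Lemma \ref{factor}.
\end{proof}

We now fix a locally finite cover of $E_+\cup E_-$ by positive and negative charts. Charts of opposite signs have disjoint closures. Let $M_\pm$ be the union of the preimages of the closed multiple branches in the charts of sign $\pm$. It is closed, and every point of $E_\pm$ is a center or lies over a multiple branch.

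\begin{definition}
A component $\Omega$ of $\Yr$ is \emph{wild} if it meets $M_+\cup M_-$, and otherwise \emph{tame}. It has \emph{type $\pm$} if $\bar\Omega$ meets $E_\pm$ or $g_\mp$ is not constant on $\Omega$.
\end{definition}

Our goal is to show that no component has both types.

\section{Stability for sections with poles}

In this section we extend \eqref{CS} to sections on $\Yr$ with poles. The size of a pole is measured by its residues against limit sections.

\begin{definition}
A \emph{polar section} of $H_+$ is a smooth section $\psi$ on the complement of a finite set in $\Yr$, which is holomorphic on finitely many punctured disks, and outside these has compact support in $\Yr$. Each disk surrounds either a regular point, or the center of a negative chart in one of its simple branches. We call the disks \emph{poles}.

A \emph{carrier} for $\psi$ is a compact set $A_-\subset U_-$, containing the centers of the poles, such that $g_-(A_-)\ne\CP^1$ and, for some $\kappa\ge0$,
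\[
\Bigl|\sum\Res(\psi f)\Bigr|\le\kappa\|f\|_{L^2(A_-)}
\]
for all limit sections $f$ of $H_-$ near $A_-$. We put $\cost(\psi)=\|\db\psi\|+\kappa$. Polar sections of $H_-$ and their carriers $A_+\subset U_+$ are defined by exchanging signs.
\end{definition}

\begin{proposition}\label{poles}
Let $\psi$ and $\chi$ be polar sections of $H_+$ and $H_-$, with disjoint carriers $A_-$ and $A_+$. Assume that each section vanishes near the centers of the poles of the other, and that
\[
\mu(A_+\cap\supp\psi)=\mu(A_-\cap\supp\chi)=0 .
\]
Then $|T(\psi,\chi)|\le C\cost(\psi)\cost(\chi)$, with $C$ universal.
\end{proposition}

\begin{proof}
Shrink the poles and add their closures to the carriers. The hypotheses still hold. Cutting $\psi$ off inside the poles gives a section $\psi_0$ with compact support in $\Yr$ and $\db\psi_0=\db\psi+\alpha$, where $\alpha$ is supported in the poles. We transplant $\psi_0$ and $\alpha$ to $\Sigma_k$.

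Let $W_k^-$ be the $\eta$-neighborhoods of sets converging to $A_-$. In $L^2(W_k^-)$, the annihilator of $\db C_c^\infty(W_k^-,H_+)$ consists of the square integrable holomorphic sections $f$ of $H_-$. So the distance from $\alpha$ to this subspace is, up to a constant, the supremum of $|\int\alpha f|$ over such $f$ of norm one. A sequence of such sections has a limit section, for which $\int\alpha f=\pm2\pi i\sum\Res(\psi f)$. By approximating the orthogonal projection of $\alpha$, we obtain $b_k\in C_c^\infty(W_k^-,H_+)$ with
\[
\lim\|\db(\psi_0-b_k)\|\le C\cost(\psi),\qquad\lim\|\db b_k\|\le\|\alpha\| .
\]
In the same way we obtain $\chi_0$, and corrections $b'_k$ supported in $W_k^+$.

Apply \eqref{CS} to $\psi_0-b_k$ and $\chi_0-b_k'$. The term $T(\psi_0,\chi_0)$ converges to $T(\psi,\chi)$. For small $\eta$ the sets $W_k^\pm$ are disjoint, so $T(b_k,b_k')=0$. Since $g_+(A_+)\ne\CP^1$, the estimate \eqref{hardy} holds on $W_k^+$ with a constant independent of $k$ and of small $\eta$. By \eqref{Tbound},
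\[
|T(\psi_0,b_k')|\le C'\,\bigl\|\,|\partial\psi_0|+a_+|\psi_0|\,\bigr\|_{L^2(W_k^+)}\,\|\db b_k'\| .
\]
The limit of the right hand side tends to zero with $\eta$, because $\mu(A_+\cap\supp\psi)=0$. The term $T(b_k,\chi_0)$ is treated symmetrically.
\end{proof}

A bounded section can be made to vanish near a puncture by a logarithmic cut-off, with arbitrarily small change in $\|\db\,\cdot\|$. We use this to arrange the support conditions in the proposition.

\section{Wild components have one type}\label{sec:wild}

Limit functions cannot distinguish the sheets of a multiple branch. We will continue two such sheets along a path, and show that stability does distinguish them near a singular point of the opposite sign.

\begin{proposition}\label{wild}
If a component $\Omega$ meets $M_+$, then it does not have type $-$.
\end{proposition}

\begin{proof}
By Lemma \ref{jensen}, $g_+$ is constant on $\Omega$. Suppose that $\bar\Omega$ meets $E_-$.

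\emph{Step 1: two paths.} Put $F=E_-\cup M_-$. The component $\Omega$ contains a point over a branch of a negative chart. So there is a piecewise smooth path $\gamma_1\colon[0,1]\to Y$ which starts over a multiple branch of a positive chart, stays in $\Omega$ for $t<1$, and ends in $F$. We may assume that for $t<1$ the point $X(\gamma_1(t))$ is not the image of a center. Let $A\subset M_+$ be the union of the preimages of the closed multiple branches in those finitely many positive charts whose images meet $X\circ\gamma_1$.

Let $Y^\circ$ consist of the regular points and the points over multiple branches of positive charts. Near any point of $Y^\circ$, the map $X$ is open and finite-to-one onto an embedded minimal disk. Paths in this disk can be lifted, by the path lifting theorem for light open maps of compact metric spaces \cite{Floyd}.

Let $\gamma_2(0)\ne\gamma_1(0)$ be a point in the same fiber of $\Phi$, and lift $X\circ\gamma_1$ to a path $\gamma_2$ starting there. By unique continuation, the germs of oriented disks at $\gamma_1(t)$ and $\gamma_2(t)$ agree as long as $\gamma_2$ stays in $Y^\circ$, so the lift can be continued. A lift on a half-open interval has a limit, since $X$ is proper with finite fibers. Since positive centers are avoided, $\gamma_2$ is defined up to the first time $t_0\le1$ at which one of the two paths meets $F$. For $t<t_0$ we have $\gamma_1(t)\ne\gamma_2(t)$, because $X$ is injective near the regular point $\gamma_1(t)$.

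For $t<t_0$, the set $A_t=A\cup\gamma_1[0,t]\cup\gamma_2[0,t]$ is compact and disjoint from $F$, and $g_+(A_t)$ is finite. By Lemma \ref{factor}, a limit section $f$ of $H_+$ near $A_t$ is, near each point of either path, pulled back from a holomorphic section on the disk. The two germs agree at time $0$. Hence
\begin{equation}\label{twins}
f(\gamma_1(t))=f(\gamma_2(t)).
\end{equation}

From now on the paths play symmetric roles. Put $y_i=\gamma_i(t_0)$ and label them so that $y_1\in F$. If $y_i\in E_-$, then $y_i$ is a center which $\gamma_i$ reaches along a simple branch, since the path avoids $M_-$ before time $t_0$. So unless $y_i\in E_+$, the path $\gamma_i$ ends in a small punctured disk $\Delta_i\subset\Yr$ about $y_i$, of some order $m_i$. Here $m_i\ge2$ only if $y_i\in E_-$. If both disks are present, we may therefore also assume $m_1\ge m_2$.

On these disks $g_+$ has the same constant value. Choose $z=z_1$ and $z_2$ in \eqref{Thol} so that $z=g=0$ at their centers. Then $z=w^{m_1}$ for a coordinate $w$ on $\Delta_1$.

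\emph{Step 2: a pole at $y_1$.} We define $\psi$ near the centers, and cut it off inside the disks.

If $m_1\ge2$, let $\psi=1/w$ on $\Delta_1$. Then $\psi\,dz$ is holomorphic, and $\{y_1\}$ is a carrier with $\kappa=0$.

If $m_1=1$, then the value $f(y_1)$ of a limit section of $H_-$ is also taken at a second place. Indeed, if $y_1$ is a center, its chart has another branch by Lemma \ref{local}(3); in this case put $A_-=\{y_1\}$. Otherwise $y_1$ is a regular point of $M_-$. Then let $A_-\subset M_-$ be the preimage of a smooth arc from the center of its branch to $\Phi(y_1)$. By Lemma \ref{factor}, $f(y_1)=f(y')$ for a second point $y'$ of the fiber.

If the other branch is $\Delta_2$, or if $y'=y_2$, let $\psi=1/z$ on $\Delta_1$ and $\psi=-1/z$ on $\Delta_2$. The residues cancel. In the remaining cases let $\psi=1/z$ on $\Delta_1$, and add to $A_-$ a small set $N$ as in \eqref{mean}, over the other branch or around $y'$. We can take $N$ disjoint from the $\Delta_i$ and from all the $A_t$.

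In every case $\psi$ has finite cost and is independent of $t$. Its carrier misses $A_t$ and meets the $\Delta_i$ in measure zero. Let $\zeta=z(\gamma_1(t))$. For $t$ near $t_0$,
\begin{equation}\label{jump}
|\psi'(\gamma_1(t))-\psi'(\gamma_2(t))|\ge c\,|\zeta|^{-1-1/m_1}.
\end{equation}
This includes the case $\Delta_1=\Delta_2$: there $\psi'=-1/(m_1zw)$, and the two values of $w$ differ by a nontrivial $m_1$-th root of unity.

\emph{Step 3: poles on the paths.} If $y_2\notin E_+$, let $\chi=dz/(z-\zeta)$ near $\gamma_1(t)$ and $\chi=-dz/(z-\zeta)$ near $\gamma_2(t)$, cut off at a radius which is a small fixed multiple of $|\zeta|$. By \eqref{twins}, $A_t$ is a carrier with $\kappa=0$. If $y_2\in E_+$, use only the first pole and add to $A_t$ a fixed small neighborhood of $y_2$. By \eqref{twins} and the mean value inequality, $\kappa$ is then bounded as $t\to t_0$. In both cases $\cost(\chi)=\cO(|\zeta|^{-1})$.

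Cut $\psi$ off logarithmically near the poles of $\chi$, away from $\supp\db\chi$. This does not change \eqref{Thol}. Since $g\to0$ at the centers, Cauchy's formula gives
\[
\int D_1\psi\;\db\chi=-2\pi i\bigl(\psi'(\gamma_1(t))-\psi'(\gamma_2(t))\bigr)+o(|\zeta|^{-1-1/m_1}).
\]
By Proposition \ref{poles} the left hand side is $\cO(|\zeta|^{-1})$. This contradicts \eqref{jump} as $t\to t_0$.
\end{proof}

\section{Tame components have at most one type}\label{sec:tame}

Let $\Omega$ be tame. It meets each chart in a union of punctured simple branches. Filling in the punctures gives a connected Riemann surface $S$, possibly of infinite genus, and a proper branched minimal immersion $X\colon S\to\R^4$ of quadratic area growth. Thus $\Omega$ is parabolic and stable, and by Micallef's theorem in its branched form \cite{M,M2}, one of $g_\pm$ is constant. We assume that $g_+$ is constant and use the notation of \eqref{Thol}.

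We call $y\in\bar\Omega\setminus\Omega$ a \emph{singular point} of $\Omega$ if the orders of the branches of $\Omega$ at $y$ add up to at least $2$. Otherwise $y$ is a \emph{crossing}, and its chart has a further branch whose preimage misses $\Omega$. We call $\Omega$ a \emph{plane} if $X$ maps $S$ isomorphically onto an affine plane.

\subsection{Holomorphic approximation of derivatives}
Let $\psi$ be meromorphic near the punctures over $y$. We say $\psi$ is \emph{continuous at $y$} if it has the same finite value at all of them. For $y\in E_-$, choose $z_1$ so that $g(y)=0$. We say $\psi$ is \emph{balanced at $y$} if $\psi\,dz_1$ has at most simple poles at these punctures, with residues adding up to zero. In that case $\sum\Res(\psi f)=0$ for all limit sections $f$ of $H_-$ near $y$.

Both conditions are preserved under multiplication by holomorphic functions of $z_1,z_2$. A holomorphic function which is square integrable near the punctures over $y\in E_-$ is balanced, and is $o(|X-X(y)|^{-1})$.

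\begin{lemma}\label{dual}
Let $\psi$ be a smooth function on $\Omega$, holomorphic outside a compact subset of $\Omega$. Assume that $\psi$ is continuous at $E_+$ and balanced at $E_-$, and that $\psi/|X|$ is square integrable outside a compact subset of $S$. Then there are holomorphic functions $h_1,h_2$ on $\Omega$, continuous at $E_+$, with
\[
\|h_j-D_j\psi\|\le C\|\db\psi\| .
\]
If at one crossing in $E_-$ we allow $\psi$ a simple pole instead, the same holds with some finite bound on the right.
\end{lemma}

\begin{proof}
Consider polar sections $\chi$ of $H_-$, supported on $\Omega$, which as forms on $S$ have at most simple poles, all over $E_+$, with residues adding up to zero at each point of $E_+$. They have finite carriers with $\kappa=0$.

Cut $\psi$ off in the region $R<|X|<2R$, by a function of gradient $\cO(1/R)$ which is constant near each puncture. Also cut it off logarithmically near $E_+$. The result is a polar section, carried by a finite set with $\kappa=0$. Its cost tends to $\|\db\psi\|$ as the cut-offs recede, and eventually they do not affect \eqref{Thol}. Proposition \ref{poles} gives
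\[
\Bigl|\int D_j\psi\;\db\chi\Bigr|\le C\|\db\psi\|\,\|\db\chi\| .
\]
For a pole at a crossing, add to the carrier a set $N$ over the further branch. By \eqref{mean} we obtain the same inequality with $\|\db\psi\|+\kappa$ in place of $\|\db\psi\|$.

By the Riesz theorem there is $h_j$, within the stated distance of $D_j\psi$, such that $\int h_j\db\chi=0$ for all these $\chi$. Forms with compact support in $\Omega$ show that $h_j$ is holomorphic there. Forms holomorphic at a puncture over $E_+$ show that the singularity of $h_j$ is removable. Forms with two opposite residues show that $h_j$ is continuous.
\end{proof}

Let $\cN$ be the space of holomorphic functions $n$ on $\Omega$ which are continuous at $E_+$ and balanced at $E_-$, with $n/|X|$ square integrable outside a compact subset of $S$. Taking $\psi=n$ in the lemma gives:
\begin{equation}\label{jacobi}
\text{for $n\in\cN$, the functions $D_jn$ are holomorphic on $\Omega$ and continuous at $E_+$.}
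\end{equation}

\subsection{Singular points}

\begin{lemma}\label{curved}
If $g_-$ is not constant, then $\Omega$ has no singular point in $E_-$.
\end{lemma}

\begin{proof}
Let $y$ be such a point, and arrange that $z_1=g=0$ at $y$. If a branch of $\Omega$ at $y$ has order $m\ge2$, write $z_1=w^m$ and let $\psi=1/w$ on it. Otherwise there are two branches of order one, and we let $\psi=\pm1/z_1$ on them. Cut $\psi$ off, and take $h_1$ from Lemma \ref{dual}.

Since $g$ vanishes at the punctures, $D_1\psi-\psi'$ is square integrable, and hence so is $h_1-\psi'$. Therefore $n=z_1h_1$ belongs to $\cN$ and has the same nonzero principal part at $y$ as $z_1\psi'$. By \eqref{jacobi}, both $D_1n$ and $\bar gD_1n$ are holomorphic. As $g$ is not constant, $dn=0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{flat}
If $g_-$ is constant, then $\Omega$ does not have singular points in both $E_+$ and $E_-$.
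\end{lemma}

\begin{proof}
Take $g=0$, so that $D_1\psi=\psi'$ and $z=z_1\colon S\to\C$ is a proper branched cover, of some degree $d$. Let $Z\subset\C$ be the discrete set of images of the punctures. Over $\C\setminus Z$, functions on the fibers form a local system with fiber $\C^d$, whose monodromy permutes the coordinates transitively. We regard elements of $\cN$ as holomorphic sections of the associated bundle. Suppose that $y_\pm\in E_\pm$ are singular points.

\emph{Step 1: $\cN$ spans a local subsystem.} Let $n\in\cN$ and $z_0\notin Z$. Let $\psi$ be $n/(z-z_0)$, cut off so as to vanish near the fiber over $z_0$, and take $h=h_1$ from Lemma \ref{dual}. Consider
\[
\tilde n=n'-(z-z_0)h .
\]
By \eqref{jacobi}, it is holomorphic on $\Omega$ and continuous at $E_+$. Away from the fiber over $z_0$ it equals $(z-z_0)(\psi'-h)+\psi$, and $\psi'-h$ is square integrable. Hence $\tilde n\in\cN$, and $\tilde n=n'$ on the fiber over $z_0$.

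Choose $n_1,\dots,n_l\in\cN$ maximal among families which are linearly independent over the meromorphic functions of $z$. Outside a discrete set, their values span the values of all elements of $\cN$. We have shown that this span contains their derivatives. So it is locally constant, and extends to a local subsystem $V$ over $\C\setminus Z$ in which all elements of $\cN$ take their values.

\emph{Step 2: $V$ contains the vectors of sum zero supported on the sheets at $y_-$.} Translate so that $z(y_-)=0$. It suffices to treat an eigenvector $v$ of the monodromy around $0$. Choose $0<\alpha\le1$ so that $\psi=z^{-\alpha}v$ is single valued on $S$ near the fiber. Then $\psi$ is balanced at $y_-$; for $\alpha=1$ this is because $v$ has sum zero. Cut $\psi$ off and take $h=h_1$ from Lemma \ref{dual}. Then $zh\in\cN$, and
\[
zh=-\alpha z^{-\alpha}v+o(1)\qquad\text{as }z\to0,
\]
on all $d$ sheets. Since $zh$ takes values in $V$, we have $v\in V$.

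\emph{Step 3: vectors in $V$ are constant on the sheets at $y_+$.} Now translate so that $z(y_+)=0$. Let $v\in V$ be an eigenvector of the monodromy around $0$, and choose $0<\alpha\le1$ so that $z^\alpha v$ is single valued. This function vanishes on the whole fiber over $0$, so it is continuous at the points of $E_+$ and balanced at the points of $E_-$ in this fiber.

By Cramer's rule, $z^\alpha v=\sum c_j(z)n_j$ with $c_j$ meromorphic at $0$. Let $p_j$ be the principal part of $c_j$, a polynomial in $1/z$. The function $n=\sum p_jn_j$ is defined on all of $S$, and near the fiber
\[
z^\alpha v=n+\textstyle\sum(c_j-p_j)n_j .
\]
As $c_j-p_j$ is holomorphic, this formula first shows that $n\in\cN$. Together with \eqref{jacobi}, it then shows that the derivative $\alpha z^{\alpha-1}v$ is continuous at $y_+$. So $v$ is constant on the sheets at $y_+$, and in fact zero there if $\alpha<1$.

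By Step 2, $V$ contains the difference $e_i-e_j$ of two coordinate vectors. Continue it along a path which takes the $i$-th sheet to a sheet at $y_+$. The resulting vector is $1$ on this sheet, and $0$ or $-1$ on a second sheet at $y_+$. This contradicts Step 3.
\end{proof}

\subsection{Crossings}

\begin{lemma}\label{crossing}
If $\bar\Omega$ meets $E_-$, but only in crossings, then $\Omega$ is a plane.
\end{lemma}

\begin{proof}
At one such crossing, arrange that $z_1=g=0$ and apply Lemma \ref{dual} to a cut-off of $1/z_1$. The function $h=h_1$ is meromorphic on $S$, with one double pole and no other, and is square integrable away from the pole.

The curve $X(S)$ has quadratic area growth, so it is algebraic \cite{Stoll}. A generic linear function $z$ is then a proper map $S\to\C$, of some degree $d$. Let $p(z)$ be the product of the values of $h$ on the fiber over $z$. It is a nonzero meromorphic function on $\C$ with at most one pole, of order at most $2$. Near infinity, $|p|^{2/d}$ is subharmonic, and it is integrable by the inequality of arithmetic and geometric means. Hence $p=o(|z|^{-d})$. So $p$ is rational with a zero of order at least $d+1$ at infinity, and $d=1$.
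\end{proof}

\begin{corollary}\label{nonplanes}
A component of $\Yr$ which is not a plane has exactly one type.
\end{corollary}

\begin{proof}
For wild components this is Proposition \ref{wild}. A tame component with both Gauss maps constant and no singular point is an unbranched cover of a plane, hence a plane. So up to exchanging signs, $g_+$ is constant, and either $g_-$ is not constant or there is a singular point in $E_+$. By Lemmas \ref{curved} and \ref{flat} there is no singular point in $E_-$, and by Lemma \ref{crossing} there is no crossing in $E_-$.
\end{proof}

If $y\in E_\pm$, every component which meets a connected neighborhood of $y$ in $U_\pm$ has type $\pm$. Let $Z_\pm$ be the union of $E_\pm$ and the components of type $\pm$ other than planes. By this remark and the corollary, $Z_+$ and $Z_-$ are closed and disjoint. In each chart of sign $\pm$, the set $Z_\pm$ consists of the center and the preimages of some of the branches, including all multiple ones. By the corollary and Lemma \ref{jensen}, $g_\pm$ is locally constant on $Z_\pm$.

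\begin{lemma}\label{planes}
A plane does not have both types.
\end{lemma}

\begin{proof}
Suppose the plane $\Omega$ has crossings $p\in E_+$ and $q\in E_-$. Let $z$ be a linear coordinate on it, and write $dz=\tau\sigma$, where $\tau$ and $\sigma$ are combinations of the coordinate sections with norm one on $\Omega$. Define $\psi$ on $\Omega$ by $\psi\sigma=dz/(z-z(q))$.

If another branch at $q$ belongs to a plane $\Omega'$, with linear coordinate $z'$, we extend $\psi$ to $\Omega'$ by $\psi\sigma=-dz'/(z'-z'(q))$. The residues cancel, and we take $A_-=\{q\}$.

Otherwise another branch at $q$ lies in $Z_-$. Let $A_-$ be the part of $Z_-$ over $\bar B_R(X(q))$, and let $f$ be a limit section of $H_-$ near $A_-$. By Lemmas \ref{lifts} and \ref{local}, the image of $Z_-$ under $(X,f)$ is, over $B_R(X(q))$, a locally finite sum of branches. Its normalization is a proper branched minimal surface in this ball, on which $|f|^2$ is subharmonic, and which passes through $(X(q),f(q))$. The mean value inequality gives $\pi R^2|f(q)|^2\le\|f\|^2_{L^2(A_-)}$. So $\kappa=\cO(1/R)$.

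In either case, cut $\psi$ off at radius $R$, and logarithmically near all punctures other than those over $q$. Since $\psi$ decays like $1/|X|$, its cost can be made arbitrarily small. Construct $\chi$ in the same way at $p$, starting from $\tau\chi=dz/(z-z(p))$. The hypotheses of Proposition \ref{poles} hold, so $T(\psi,\chi)\to0$ as the cut-offs recede.

On the other hand, in \eqref{Thol} only the cut-off of $\chi$ at $q$ contributes in the limit. On $\Omega$ it contributes
\[
2\pi i\Res_{z=z(q)}\frac{-dz}{(z-z(q))^2(z-z(p))}=\frac{2\pi i}{(z(q)-z(p))^2}\ne0 .
\]
The sections overlap elsewhere only if the same plane $\Omega'$ was used at $p$ and at $q$. Then $\Omega'$ has the same $g_+$ and $g_-$ as $\Omega$, hence the same image. Both sections have the opposite sign there, so the contribution of $\Omega'$ equals that of $\Omega$. This is a contradiction.
\end{proof}

Combining the above, we obtain:

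\begin{theorem}\label{liouville}
For any locally pure sequence there is a sign such that, for every $R$, the diameter of $g_\pm(P(x_k,R))$ tends to zero along the ultrafilter.
\end{theorem}

\begin{proof}
Let $Y_\pm$ be the union of $E_\pm$ and all components of type $\pm$. These sets are open, and they are disjoint by Corollary \ref{nonplanes} and Lemma \ref{planes}. The rest of $Y$ is a union of components of $\Yr$, so it is open too. Since $Y$ is connected, one of $Y_\pm$ is empty, say $Y_-$. Then $Y=U_+$, and $g_+$ is constant on every component of $\Yr$ and on every multiple branch. So $g_+$ is locally constant, hence constant. It is the locally uniform limit of the Gauss maps of the $X_k$, by Lemma \ref{local}.
\end{proof}

\section{Purity and compactness}

We now prove the results stated in the introduction.

\begin{theorem}\label{purity}
For all $\Lambda,\delta>0$ there is $\epsilon>0$ such that, for every proper stable minimal immersion $X\colon\Sigma\to B_1\subset\R^4$ of area at most $\Lambda$, the set $P(x,\epsilon)$ is $\delta$-pure whenever $|X(x)|\le\frac12$.
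\end{theorem}

\begin{proof}
We may assume $\delta\le\delta_0$. Suppose there are counterexamples $X_k$ with $\epsilon\to0$. For $|X_k(x)|<\frac34$ put $e(x)=\frac34-|X_k(x)|$, and let $r(x)$ be the largest $r\le e(x)$ such that $P(x,r)$ is $\delta$-pure. The infimum of $r/e$ is positive for each $k$, since $X_k$ is smooth and proper, and it tends to zero as $k\to\infty$.

Choose $x_k$ at which $r/e$ is at most twice this infimum, and put $r_k=r(x_k)$. Then $r(x)\ge r_k/4$ whenever $|X_k(x)-X_k(x_k)|\le e(x_k)/2$. Restrict to this ball, translate its center to the origin, and dilate by $4/r_k$. By monotonicity the area ratios are bounded, so we obtain a locally pure sequence. For large $k$, the set $P(x_k,5)$ in the rescaled surface is not $\delta$-pure. This contradicts Theorem \ref{liouville}.
\end{proof}

\begin{theorem}\label{compactness}
Let $X_k\colon\Sigma_k\to U\subset\R^4$ be proper stable minimal immersions with locally uniformly bounded area. Then a subsequence converges to a varifold which, near every point of $U$, is a finite sum of branched minimal disks with positive integer multiplicities. If the $X_k$ instead have Morse index at most $I$, the same holds outside a set of at most $I$ points.
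\end{theorem}

\begin{proof}
A subsequence converges to an integral varifold \cite{Allard}, which is determined by its weight measure. Let $\xi\in U$. By Theorem \ref{purity}, there is $\epsilon>0$ such that every component of $X_k^{-1}(B_\epsilon(\xi))$ is $\delta_0$-pure. By monotonicity, boundedly many of these components reach $B_{\epsilon/2}(\xi)$. Pass to a further subsequence on which their number and signs are fixed, and apply Lemma \ref{lifts} to each, with $N=0$. Each limit cycle has finitely many points over $\xi$. Near $\xi$, the weight measure is the sum of the area measures of the branches at these points.

For the last statement, note that $X_k$ cannot be unstable over each of $I+1$ disjoint balls. By a diagonal argument, after passing to a subsequence, all but at most $I$ points have a neighborhood over which $X_k$ is eventually stable.
\end{proof}

\begin{corollary}\label{sheeting}
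Let $\Pi_1,\dots,\Pi_q\subset\R^4$ be planes through the origin, no two of which are complex for a common orthogonal complex structure. If proper stable minimal immersions into $B_1$ converge as varifolds to the union of the $\Pi_i$ with multiplicity one, then over $B_{1/2}$ they eventually consist of $q$ disjoint components, which converge smoothly to the $\Pi_i$.
\end{corollary}

\begin{proof}
Take $\delta\le\delta_0$ smaller than the distance between any two values of $g_+$, or of $g_-$, on distinct $\Pi_i$ with any orientations. Let $|X_k(x_k)|\le\frac34$. By Theorem \ref{purity}, applied in smaller balls, $P(x_k,\epsilon)$ is $\delta$-pure for a fixed $\epsilon$. By Lemma \ref{lifts} and the choice of $\delta$, any limit of these pieces is a disk in a single $\Pi_i$, with multiplicity one. Allard's theorem gives a uniform curvature bound, and the statement follows.
\end{proof}

\begin{remark}
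The corollary applies to two planes which meet along a line. Rescalings of Scherk's singly periodic surface converge to such a pair, which shows that stability is needed here and in Theorem \ref{purity}. The curves $zw=t$ show that the condition on the planes is needed as well.
\end{remark}

\end{document}
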